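\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\QQ{{\mathbb Q}}
\def\La{\Lambda}
\def\Si{\Sigma}
\def\Ga{\Gamma}
\def\De{\Delta}
\def\la{\lambda}
\def\ga{\gamma}
\def\de{\delta}
\def\ve{\varepsilon}
\def\cX{{\mathcal X}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newtheorem{maintheorem}{Theorem}
\newenvironment{demo}{\noindent{\bf Proof: }}{\hfill$\Box$\medskip}

\title{Prevalence and density of robust heterodimensional cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diffeomorphism with a heterodimensional cycle of coindex one can be
perturbed to have a robust cycle. We show that, for partially hyperbolic
cycles, the perturbation is almost never needed. In every $C^2$
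one-parameter family, for Lebesgue almost every parameter, each partially
hyperbolic cycle between basic sets that is unfolded with nonzero speed is
homoclinically related to a $C^1$-robust cycle. Nothing is assumed about
dimensions, thickness or multipliers. We also prove that robust cycles have
positive lower density at every nondegenerate cycle of this kind, so
hyperbolicity never has full density at such a bifurcation.
\end{abstract}

\section*{Introduction}

This paper is about the size, in the sense of Lebesgue measure, of the set
of parameters for which a family of diffeomorphisms has robust
heterodimensional cycles. By \cite{BD2} and \cite{LT}, robust cycles are
dense among the cycles of coindex one. We ask whether they are also typical.

We first fix the terminology. Let $f$ be a diffeomorphism of a closed
manifold $M$. A {\em basic set\/} is a transitive, locally maximal
hyperbolic set, possibly a periodic orbit. Its {\em index\/} is the
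dimension of its unstable bundle. Two transitive hyperbolic sets are
{\em homoclinically related\/} if the unstable set of each one meets the
stable set of the other transversely. We write $W^s(P)$ and $W^u(P)$ for the
invariant manifolds of the orbit of a saddle $P$. The closure of their
transverse intersections is the {\em homoclinic class\/} $H(P)$.

A {\em cycle\/} (heterodimensional, of coindex one) consists of basic sets
$\La$ and $\Si$, of indices $d_u$ and $d_u+1$, and of points
$$
x\in W^u(\La)\cap W^s(\Si),\qquad y\in W^u(\Si)\cap W^s(\La).
$$
It is {\em partially hyperbolic\/} if the union of $\La$, $\Si$ and the
orbits of $x$ and $y$ has a dominated splitting
$E^{ss}\oplus E^c\oplus E^{uu}$ with $\dim E^c=1$ and $\dim E^{uu}=d_u$.
Then the intersection at $y$ is transverse. The two leaves through $x$ are
tangent to $E^{uu}$ and $E^{ss}$, so a perturbation can separate them.

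Suppose that $f=f_{t_0}$ belongs to a $C^2$ family, meaning that
$(t,z)\mapsto f_t(z)$ is $C^2$. Take a unit covector $\omega$ at $x$
vanishing on $E^{ss}\oplus E^{uu}$. The covectors
$\omega_j=\omega\circ Df^{-j}$ at $f^j(x)$ decay exponentially as
$j\to\pm\infty$. The {\em speed\/} of the cycle is
\begin{equation}\label{e.speed}
v=\sum_{j\in\ZZ}\omega_j\big(\partial_tf_t|_{t=t_0}(f^{j-1}(x))\big).
\end{equation}
It is the rate at which the two leaves separate, see
Section~\ref{ss.periodic}.

Cycles are made robust by the blenders of \cite{BD1}. We call a transitive
hyperbolic set $\Ga$ a {\em blender for the saddle $Q$\/} if
\begin{itemize}
\item its index is one less than that of $Q$, and $W^s(\Ga)$ meets $W^u(Q)$
transversely;
\item there is a compact disk $D\subset W^s(Q)$, of full dimension in
$W^s(Q)$, such that for every diffeomorphism $C^1$-close to $f$ the unstable
set of the continuation of $\Ga$ meets every disk $C^1$-close to $D$.
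\end{itemize}
In that case the invariant sets of the continuations of $\Ga$ and $Q$ meet
cyclically on a $C^1$-neighborhood of $f$, that is, $f$ has a
{\em robust cycle.\/} We say that a cycle $(\La,\Si,x,y)$ is {\em stable\/}
if $\La$ is homoclinically related to a blender for a saddle of $\Si$, and
the same holds for $f^{-1}$ with $\La$ and $\Si$ exchanged. These are
$C^1$-open conditions on the pair $(\La,\Si)$.

Bonatti and D\'\i az \cite{BD2} obtained robust cycles from any cycle of
coindex one by $C^1$-small perturbations. Bonatti, D\'\i az and Kiriki
\cite{BDK} showed that, apart from some exceptions which do occur
\cite{BD3}, the robust cycle can be related to the initial saddles. Li and
Turaev \cite{LT} proved the corresponding results in every regularity, and
found open sets of robust cycles in generic unfoldings with at least two
parameters. These are approximation theorems. They allow the parameters with
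a cycle that is not stable to form a nowhere dense set of positive measure.
This is a real issue when the basic sets are nontrivial. The parameters with
a cycle then resemble the difference of two regular Cantor sets, and such a
difference can be a Cantor set of positive measure \cite{Sa}.

For homoclinic tangencies on surfaces the measure theory is well developed.
Hyperbolicity has full density at the bifurcation when the horseshoe has
dimension less than one \cite{PT}. When the dimension exceeds one,
generically, stable tangencies have positive density, and together with the
hyperbolic parameters they have full density \cite{MY}. For heterodimensional
cycles, the density has been studied for special classes of arcs. There are
arcs that are nonhyperbolic for all parameters just after the bifurcation
\cite{D}, arcs for which hyperbolicity has density close to one \cite{DR1},
and arcs for which robustly nonhyperbolic dynamics has positive density
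\cite{DR2}.

Our purpose is to answer two questions for partially hyperbolic cycles: is
almost every cycle stable, and can hyperbolicity have full density at a
generic heterodimensional bifurcation? The first answer needs no genericity.

\begin{maintheorem}\label{t.ae}
Let $(f_t)$ be any $C^2$ one-parameter family of diffeomorphisms of $M$. For
Lebesgue almost every $t$, every partially hyperbolic cycle of $f_t$ with
nonzero speed is stable.
\end{maintheorem}

The hypothesis on the speed cannot be dropped, as a constant family with a
cycle that is not stable shows. It is automatic in two natural situations.
We say that $f$ is {\em partially hyperbolic\/} if it has a dominated
splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$ with $E^{ss}$ contracted,
$E^{uu}$ expanded and $\dim E^c=1$.

\begin{maintheorem}\label{t.prev}
Let $f$ be a $C^2$ diffeomorphism of $M$.
\begin{itemize}
\item[(a)] Suppose that $f$ is partially hyperbolic and preserves an
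orientation of $E^c$. Let $(V^t)$ be the flow of a smooth vector field $V$
positively transverse to $E^{ss}\oplus E^{uu}$. For almost every small $t$,
all cycles of $V^t\circ f$ are stable.
\item[(b)] Let $V_1,V_2,\dots$ be smooth vector fields whose span is
$C^0$-dense, with $\sum\|V_j\|_{C^2}$ small. Choose $a_1,a_2,\dots$
independently and uniformly in $[-1,1]$. Almost surely, all partially
hyperbolic cycles of $f_a=\exp(\sum a_jV_j)\circ f$ are stable.
\end{itemize}
Moreover, if a partially hyperbolic diffeomorphism has a stable cycle, then
$H(P)=H(Q)$ for all saddles $P\in\La$ and $Q\in\Si$, and this equality
persists under $C^1$ perturbations.
\end{maintheorem}

Thus, in the partially hyperbolic setting, two homoclinic classes joined by
a cycle almost surely coincide.

For the second question, consider a partially hyperbolic cycle with
$y\in W^u(Q)\cap W^s(P)$ for saddles $P\in\La$ and $Q\in\Si$. The main case
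is that of a cycle between two periodic orbits. Let $0<\la<1<\ga$ be the
central eigenvalues at $P$ and $Q$ of $f^\pi$, where $\pi$ is twice a common
period. Let $\phi$ and $\psi$ be the central linearizing coordinates of $P$
and $Q$ (Section~\ref{ss.window}), restricted to the curve
$W^u(Q)\cap W^s(P)$ through $y$. The cycle is {\em nondegenerate\/} if
$$
\frac{\log\la}{\log\ga}\notin\QQ,\qquad \phi(y)\,\psi(y)\ne0,\qquad
\Big|\frac{\phi'(y)}{\phi(y)}\Big|\ne\Big|\frac{\psi'(y)}{\psi(y)}\Big|.
$$

\begin{maintheorem}\label{t.density}
Let $(f_t)$ be a $C^2$ family such that $f_0$ has a nondegenerate partially
hyperbolic cycle with nonzero speed. The set $R$ of parameters with a robust
cycle satisfies
$$
\liminf_{r\to0^+}\frac{\Leb(R\cap[-r,r])}{2r}>0 .
$$
In particular, the parameters with hyperbolic chain recurrent set do not have
density one at $0$.
\end{maintheorem}

So the theorem of \cite{PT} has no counterpart for these cycles, however thin
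the basic sets are. Conditions of this type on $\la,\ga,\phi,\psi$ appear in
\cite{LT}. For twisted cycles between periodic orbits (type I there), our
construction is close to theirs and we claim little novelty.
Theorem~\ref{t.density} also covers the untwisted case, with a single
parameter, and connections $x$ between nonperiodic leaves. We do not treat
cycles that are not partially hyperbolic.

\medskip

Here is the idea of the proofs. At every small scale near a parameter with a
cycle, the return maps to a neighborhood of $y$ converge to the
one-dimensional maps $s\mapsto s'$ defined by
$$
X\,\psi(s')=\mu+Y\,\phi(s).
$$
Here $\mu$ is the rescaled parameter, while $X$ and $Y$ record the times
spent near $Q$ and $P$. These maps contract if $|Y|\ll|X|$ and expand if
$|X|\ll|Y|$. A blender appears when the fixed point of a contraction crosses
that of an expansion. With only one connection $x$, having both maps at the
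same parameter requires arithmetic conditions. This leads to
Theorem~\ref{t.density}. At a density point of the parameters with cycles,
however, a second connection comes for free. The first one supplies the
contraction, and the second one, at a smaller scale, supplies the expansion.
The resulting blenders open holes of definite relative size in the set of bad
parameters, which proves Theorem~\ref{t.ae}.

Several ingredients are borrowed. The reduction of a cycle to interval maps
goes back to \cite{D,DR2}, and the cross form of the return maps to
\cite{Sh}. Balanced products of contractions and expansions are used in
\cite{BD2,LT}, and two connections are used for stabilization in \cite{BDK}.
The covering criterion for blenders is standard \cite{BD1,NP}. The deduction
of an inclusion of homoclinic classes from the blender property follows
\cite{D,DS}.

Section~\ref{s.crossing} contains the one-dimensional argument, and
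Section~\ref{s.blender} lifts it to diffeomorphisms. In
Section~\ref{s.returns} we prove the convergence of the return maps. The
three theorems are proved in Sections~\ref{s.ae}, \ref{s.prev} and
\ref{s.density}. We use freely the invariant manifold theorem with
parameters, the graph transform, the inclination lemma, and the persistence
of dominated splittings; see \cite{HPS,BDV}.

\section{Crossing systems of interval maps}\label{s.crossing}

A {\em contraction\/} of a compact interval $I$ is a $C^1$ map
$g\colon I\to\inte I$ with $0<|g'|<1$. A {\em crossing system\/} consists of
contractions $g_\mu$, $c_\mu$ of $I$ and a point $z_\mu\in\inte I$. They
depend continuously (in the $C^1$ topology) on $\mu$ in a compact interval
$A$, and the fixed points $p_\mu$ of $g_\mu$ and $q_\mu$ of $c_\mu$ satisfy:
\begin{description}
\item[(C1)] $z_\mu\ne q_\mu$ for every $\mu\in A$;
\item[(C2)] $p_\mu-q_\mu$ takes both signs on $A$.
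\end{description}
We denote by $h_\mu\colon c_\mu(I)\to I$ the expanding inverse of $c_\mu$. A
word in $g_\mu$ and $h_\mu$ is {\em defined on\/} an interval if each
successive image of that interval is interior to the domain of the next
letter.

\begin{prop}\label{p.crossing}
Given a crossing system, there are nontrivial compact intervals $A'\subset A$
and $J\subset\inte J'\subset J'\subset\inte I$, an integer $\ell$, and
finitely many words $w_j$ such that, for every $\mu\in A'$:
\begin{itemize}
\item[(a)] each $w_j$ is defined on $J'$ and is a contraction of $J'$;
\item[(b)] $J\subset\bigcup_j w_j(\inte J)$;
\item[(c)] $p_\mu\in\inte J'$ and $c_\mu^\ell(z_\mu)\in\inte J$.
\end{itemize}
\end{prop}

\begin{demo}
The conclusions are open in $\mu$, so it suffices to obtain them for one
parameter. By (C1), after reversing the orientation of $I$ if necessary,
$z_\mu>q_\mu$ on $A$. Put $d_\mu=p_\mu-q_\mu$. By (C2), some component $A_0$
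of $\{d_\mu>0\}$ has an endpoint $\mu_*$ with $d_{\mu_*}=0$.

For $\mu\in A_0$ use the coordinate $u=(s-p_\mu)/d_\mu$, in which $p_\mu=0$
and $q_\mu=-1$. As $\mu\to\mu_*$, the maps $g_\mu^2$ and $h_\mu^2$ converge,
in the $C^1$ sense on compact sets, to
$$
G(u)=\alpha u,\qquad H(u)=\beta(u+1)-1,
\qquad\mbox{for some } 0<\alpha<1<\beta .
$$
There are arbitrarily large $n,m$ with $\alpha^n\beta^m$ arbitrarily close to
$1$. For these,
$$
T(u)=G^nH^m(u)=\alpha^n\beta^m(u+1)-\alpha^n
$$
is arbitrarily close to the translation $u\mapsto u+1$.

Fix an integer $n_0\ge3/\alpha$ and a number $R_0>n_0/(1-\alpha)$. Let
$J=[1,3]$ and $J'=[-R_0,R_0]$. The maps $u\mapsto\alpha(u+j)$, for
$0\le j\le n_0$, are contractions of $J'$. Their images of $\inte J$ cover
$(\alpha,\alpha(n_0+3))$, which contains $J$. Fix $n,m$ so that the maps
$G\circ T^j$ are also contractions of $J'$ whose images of $\inte J$ cover
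$J$. Then the words
$$
w_j=g_\mu^2\circ(g_\mu^{2n}\circ h_\mu^{2m})^j,\qquad 0\le j\le n_0,
$$
satisfy (a) and (b) for all $\mu\in A_0$ between $\mu_*$ and some
$\mu_1\in A_0$, including $\mu_1$. Also $p_\mu\in\inte J'$.

Let $u_\ell(\mu)$ be the coordinate of $c_\mu^\ell(z_\mu)$. Since
$u_\ell(\mu_1)\to-1$ as $\ell\to\infty$, we can fix an even $\ell$ with
$u_\ell(\mu_1)<2$. As $c_\mu^\ell$ is increasing,
$c_{\mu_*}^\ell(z_{\mu_*})>q_{\mu_*}=p_{\mu_*}$. Hence
$u_\ell(\mu)\to+\infty$ as $\mu\to\mu_*$. So $u_\ell(\mu)=2$ for some $\mu$
between $\mu_*$ and $\mu_1$, and (c) holds there.
\end{demo}

\section{From crossing systems to blenders}\label{s.blender}

A {\em box\/} is a chart of $M$, with coordinates $(\xi,s,\eta)$, defined on a
neighborhood of $D^s\times I\times D^u$. Here $D^s$ and $D^u$ are closed unit
balls and $\dim D^u=d_u$. Products carry the maximum norm.

Let $w\colon I_0\to I$ be a $C^1$ embedding of a compact interval
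$I_0\subset I$. A {\em $\de$-branch of $f$ over $w$\/} is an iterate $f^n$,
$n\ge1$, together with a $C^1$ map $\Phi$ defined near
$D^s\times I_0\times D^u$. We require that on this set $\Phi$ be at $C^1$
distance less than $\de$ from $(\xi,s,\eta')\mapsto(0,w(s),0)$, and that
$$
\Phi(\xi,s,\eta')=(\xi',s',\eta)\quad\Longrightarrow\quad
f^n(\xi,s,\eta)=(\xi',s',\eta').
$$
A {\em $\theta$-horizontal disk at $s_0$\/} is the graph of a map
$\xi\mapsto(s,\eta)$, defined on $D^s$, that is $\theta$-close in the $C^1$
norm to the constant $(s_0,0)$. {\em Vertical disks,\/} which are graphs over
$D^u$, are defined symmetrically.

\begin{rema}\label{r.ift}
{\rm For small $\de$ and $\theta$, the implicit function theorem gives the
following. The estimates are uniform when $w$ ranges over a compact family
and $s_0$ stays away from the ends of $I_0$.
\begin{itemize}
\item[(1)] Suppose that $w(I_0)$ is interior to the domain of $\hat w$. Then
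$\de$-branches over $w$ and $\hat w$ compose to a $\de'$-branch over
$\hat w\circ w$, where $\de'\to0$ as $\de\to0$.
\item[(2)] The preimage by a $\de$-branch of a $\theta$-horizontal disk at
$w(s_0)$ contains an $O(\de)$-horizontal disk at a point
$s_0+O(\theta+\de)$. Indeed, one solves for $(s,\eta')$ the condition that
$(\xi',s',\eta')$ lie on the given disk. For $\de=\theta=0$ it reads
$w(s)=w(s_0)$, $\eta'=0$, and $\xi$ enters only through terms of $C^1$ size
$O(\de)$. In the same way, the image of a $\theta$-vertical disk at $s_0$
contains an $O(\de)$-vertical disk at a point $w(s_0)+O(\theta+\de)$.
\item[(3)] A $\de$-branch persists under $C^1$-small perturbations of $f$.
\end{itemize}}
\end{rema}

Fix a crossing system. Suppose that for each $i\in\NN$ and $\mu\in A$ we have
a diffeomorphism $f_{i,\mu}$, a box, and saddles $P$ and $Q$ of indices $d_u$
and $d_u+1$. Consider the following conditions, where the limits are as
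$i\to\infty$, uniformly in $\mu$.
\begin{description}
\item[(B1)] $W^u(Q)$ and $W^s(P)$ contain graphs converging in the $C^1$ sense
to $\{\xi=0\}$ and $\{\eta=0\}$, respectively.
\item[(B2)] There are $o(1)$-branches of $f_{i,\mu}$ over $g_\mu$ and over
$h_\mu$.
\item[(B3)] $W^s(Q)$ contains an $o(1)$-horizontal disk at $z_\mu$.
\item[(B4)] $W^u(P)$ contains an $o(1)$-vertical disk at some point of
$\inte I$ independent of $i$ and $\mu$.
\end{description}

\begin{prop}\label{p.blender}
Assume {\rm (B1)--(B3)} and let $A'$ be as in
Proposition~\ref{p.crossing}. For all large $i$ and all $\mu\in A'$, the
diffeomorphism $f_{i,\mu}$ has a blender $\Ga$ for $Q$. If {\rm (B4)} also
holds, then $\Ga$ is homoclinically related to $P$.
\end{prop}

\begin{demo}
By (B2) and Remark~\ref{r.ift}(1), there are $\de$-branches $\Phi_j$ over the
maps $w_j|_{J'}$, with $\de\to0$ as $i\to\infty$. By
Proposition~\ref{p.crossing}(a), for large $i$ each $\Phi_j$ maps
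$D^s\times J'\times D^u$ into itself with Lipschitz constant less than one.
So for each two-sided sequence $(j_n)$ the equations
$$
(\xi_{n+1},s_{n+1},\eta_n)=\Phi_{j_n}(\xi_n,s_n,\eta_{n+1})
$$
have a unique solution in that set. It lies on an orbit of $f_{i,\mu}$, and
it depends continuously on $(j_n)$. The union $\Ga$ of these orbits is
compact and transitive.

We can also solve the equations for $n\ge0$ with $(\xi_0,s_0)$ prescribed.
This gives a graph over $D^s\times J'$, which is $C^1$-close to $\{\eta=0\}$
and whose tangent vectors are exponentially contracted by forward iteration.
Solving them for $n<0$ with $\eta_0$ prescribed gives an $O(\de)$-vertical
disk, which is exponentially contracted by backward iteration. Thus $\Ga$ is
hyperbolic of index $d_u$, and these graphs are pieces of its stable and
unstable manifolds. By (B1), the stable pieces meet $W^u(Q)$ transversely and
the unstable pieces meet $W^s(P)$ transversely.

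By Proposition~\ref{p.crossing}(b) and compactness, each point of $J$ equals
$w_j(s_0)$ for some $j$ and some $s_0\in J$ at a definite distance from
$\partial J$. Fix $\theta$ much smaller than that distance, and take
$\de\ll\theta$. By Remark~\ref{r.ift}(2), each $\theta$-horizontal disk at a
point of $J$ contains the image, under one of the branches, of another such
disk. Repeating this, we get a nested sequence of nonempty compact subsets of
the first disk. A point in their intersection solves the equations for all
$n<0$, so it lies in $W^u(\Ga)$. By Remark~\ref{r.ift}(3), the same holds for
the continuation of $\Ga$ under $C^1$ perturbations.

Now pull back the disk in (B3) $\ell$ times by the branch over $h_\mu$. We
obtain an $o(1)$-horizontal disk $D\subset W^s(Q)$ at
$c_\mu^\ell(z_\mu)\in\inte J$, defined over a slightly larger ball than
$D^s$. Every disk close to $D$ contains a $\theta$-horizontal disk at a point
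of $J$. Hence $\Ga$ is a blender for $Q$.

Finally, apply the branch over $g_\mu$ a bounded number of times to the disk
in (B4). Since $p_\mu\in\inte J'$, we get a vertical disk of $W^u(P)$ at a
point of $\inte J'$. It crosses the stable pieces of $\Ga$ transversely.
\end{demo}

\section{Return maps at small scales}\label{s.returns}

Let $(f_t)$ be a $C^2$ family, with $t$ in a compact interval around $0$, and
write $f=f_0$. Let $\La_t$ and $\Si_t$ be continuations of basic sets $\La$
and $\Si$ of indices $d_u$ and $d_u+1$.

For $N\in\NN$, let $\cX_N$ be the set of pairs $(t,x)$ such that:
\begin{itemize}
\item $x\in f_t^N(W^u_{loc}(\La_t))\cap f_t^{-N}(W^s_{loc}(\Si_t))$, where the
local manifolds are closed and of a fixed small size;
\item the union of $\La_t$, $\Si_t$ and the orbit of $x$ has an invariant
splitting $E^{ss}\oplus E^c\oplus E^{uu}$, with $\dim E^c=1$ and
$\dim E^{uu}=d_u$, which is dominated with factor $1/2$ at time $N$;
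\item the number $v$ in (\ref{e.speed}) satisfies $|v|\ge1/N$.
\end{itemize}
Uniform domination passes to limits, and the series (\ref{e.speed}) converges
uniformly under the first two conditions. Hence $\cX_N$ is compact.

\subsection{The central window}\label{ss.window}

Assume that $f$ has a partially hyperbolic cycle between $\La$ and $\Si$.
Periodic points are dense in basic sets, the intersection at $y$ is
transverse, and the splitting extends to all orbits that stay near the cycle.
So we may suppose that $y$ lies in the stable manifold of a periodic point
$P\in\La$ and in the unstable manifold of a periodic point $Q\in\Si$. Let
$\pi$, $\la$, $\ga$ be as in the Introduction. We keep the names $P$ and $Q$
for the continuations.

In a chart centered at $P$, let $\ell_P$ be an eigencovector of $Df^\pi(P)$
for $\la$. On the stable manifold of the point $P$, define
\begin{equation}\label{e.phi}
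\phi=\lim_{n\to\infty}\la^{-n}\,\ell_P\circ f^{n\pi}.
\end{equation}
The function $\ell_P\circ f^\pi-\la\ell_P$ vanishes to second order at $P$.
On compact parts of the stable manifold, $f^{n\pi}$ is $O(\la^n)$ in the
$C^1$ norm, because $\la$ is the simple leading stable eigenvalue. So the
limit exists in the $C^1$ sense, $\phi\circ f^\pi=\la\phi$, and
$d\phi(P)=\ell_P$. Since $E^c(f^{n\pi}(y))\to E^c(P)$, the differential
$d\phi$ does not vanish on $E^c(y)$. Using $f^{-1}$, define in the same way
$\psi$ on the unstable manifold of $Q$, with $\psi\circ f^\pi=\ga\psi$.

The two manifolds meet near $y$ along a curve tangent to $E^c(y)$. After
sliding $y$ slightly along it if necessary, and multiplying $\phi$, $\psi$
and the eigencovectors by constants, we have $\phi(y)=\psi(y)=1$. Take
coordinates $(\xi,s,\eta)$ centered at $y$ in which the pieces of $W^u(Q)$
and $W^s(P)$ through $y$ are $\{\xi=0\}$ and $\{\eta=0\}$. Then
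$\phi=\phi(\xi,s)$ and $\psi=\psi(s,\eta)$. We abbreviate
$\phi(s)=\phi(0,s)$ and $\psi(s)=\psi(s,0)$.

Fix a small interval $I$ centered at $0$ near which $\phi,\psi,\phi',\psi'$
do not vanish. The {\em $\kappa$-box\/} is the box with coordinates
$(\xi/\kappa,s,\eta/\kappa)$.

\begin{prop}\label{p.returns}
Let $(\tau_i,x_i)\in\cX_N$ with $\tau_i\to0$, and let $\ve_i\to0^+$. After
passing to a subsequence, there are parameters $t_i=\tau_i+O(\ve_i)$ and
nonzero numbers $a,b$ with the following property.

Let $\rho_i\to0^+$ satisfy $(|\tau_i|+\ve_i)\log\rho_i\to0$. Let $n_i,m_i$ be
integers such that
$$
a\la^{n_i}/\rho_i\to Y\ne0,\qquad b\ga^{-m_i}/\rho_i\to X\ne0 .
$$
Put $t=t_i+\ve_i\rho_i\mu$. If $\kappa_i\to0$ slowly enough, then in the
$\kappa_i$-box, uniformly for bounded $\mu$, the maps $f_t$ satisfy
{\rm (B1)} and:
\begin{itemize}
\item[(i)] they have an $o(1)$-branch over any $w\colon I_0\to I$ such that
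\begin{equation}\label{e.model}
X\,\psi(w(s))=\mu+Y\,\phi(s);
\end{equation}
\item[(ii)] if $z\in I$ and $X\psi(z)=\mu$, then $W^u(P)$ contains an
$o(1)$-vertical disk at $z$;
\item[(iii)] if $z\in I$ and $\mu+Y\phi(z)=0$, then $W^s(Q)$ contains an
$o(1)$-horizontal disk at $z$.
\end{itemize}
\end{prop}

The point is that $\rho_i$ may tend to zero as slowly as we wish. The rest of
this section proves the proposition. We may assume that $x_i\to x$, so
$(0,x)\in\cX_N$. Take coordinates $(\bar\xi,\zeta,\bar\eta)$ centered at $x$
whose axes are tangent to $E^{ss}(x)$, $E^c(x)$ and $E^{uu}(x)$.

\subsection{Distortion near the basic set}\label{ss.distortion}

A {\em segment\/} of length $K$ is a sequence $z_j=f_t^{-j}(z_0)$,
$0\le j\le K$, with $t$ small and $z_0$ close to $x$, which stays in a small
neighborhood of $\La\cup\{f^{-j}(x):j\ge0\}$. Let $T_j$ be the pull-back to
$z_j$ of the tangent plane $\{d\bar\eta=0\}$ at $z_0$. These planes stay
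close to $E^{ss}\oplus E^c$, which over $\La$ is the stable bundle. The
{\em stable derivative\/} of the segment is $B=Df_t^K\colon T_K\to T_0$. We
identify nearby planes by orthogonal projection in a chart.

\begin{lemm}\label{l.distortion}
There is a constant $C$ with the following properties.
\begin{itemize}
\item[(a)] If $B=B_1B_2$ is split at an intermediate time, then
$\|B\|\ge C^{-1}\|B_1\|\|B_2\|$. As $K\to\infty$ and $(t,z_0)\to(0,x)$, every
limit of $B/\|B\|$ has image $E^c(x)$.
\item[(b)] Suppose that two segments of length $K$, for parameters $t$ and
$t'$, stay close to each other, and that
$$
\sigma=d(z_0,z_0')+d(z_K,z_K')+K|t-t'|\le1 .
$$
Then their stable derivatives satisfy $\|B'-B\|\le C\sigma\|B\|$. In
particular, by symmetry, $\|B\|$ and $\|B'\|$ are comparable.
\end{itemize}
\end{lemm}

\begin{demo}
By domination, the maps $A_j=Df_t\colon T_j\to T_{j-1}$ strictly preserve a
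cone field around $E^c$. Take a vector of $T_K$ in this cone, and let $e_j$
be the factor by which $A_j$ multiplies the length of its iterate. The
numbers $e_j$ are bounded away from zero, and
\begin{equation}\label{e.mult}
e_j\cdots e_l\le\|A_j\cdots A_l\|\le C\,e_j\cdots e_l\qquad(j\le l).
\end{equation}
The other singular values of $A_j\cdots A_l$ are exponentially smaller than
the norm. Along the backward orbit of $x$, the images of the cones shrink to
$E^c(x)$. This proves (a).

For (b), hyperbolicity gives $\theta<1$ with
$$
d(z_j,z_j')\le C\big(\theta^jd(z_0,z_0')+\theta^{K-j}d(z_K,z_K')+|t-t'|\big).
$$
Backward iteration contracts the distance between planes in the stable cone,
and $Df_t(z)$ is Lipschitz in $(t,z)$. Since $T_0=T_0'$ in our coordinates,
$$
d(T_j,T_j')\le C\sum_{l\le j}\theta^{j-l}\big(d(z_l,z_l')+|t-t'|\big).
$$
Summing over $j$ gives $\sum\|A_j'-A_j\|\le C\sigma$. Expand the product of
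the factors $A_j+(A_j'-A_j)$, and apply (\ref{e.mult}) to each unperturbed
block. We get
$$
\|B'-B\|\le C\,e_1\cdots e_K
\Big(\prod_j\big(1+C\|A_j'-A_j\|/e_j\big)-1\Big),
$$
which is at most a constant times $\sigma\|B\|$.
\end{demo}

\subsection{Periodic connections}\label{ss.periodic}

Let $k_i$ be the first length for which the stable derivative of the
$f_{\tau_i}$-segment with $z_0=x_i$ has norm at most $\ve_i$. That norm is
then comparable to $\ve_i$. Also $k_i\to\infty$ and $k_i=O(|\log\ve_i|)$.

The preimage of $\{\bar\eta=\bar\eta(x_i)\}$ by $f_{\tau_i}^{k_i}$ contains a
disk of uniform size around $f_{\tau_i}^{-k_i}(x_i)$, tangent to the stable
cone. Fix a finite, sufficiently dense subset of $\La\cap W^u(P)$. The local
unstable manifold of the continuation of one of its points crosses that disk
near its center. Push this local manifold forward $k_i$ times along the
segment. We get a piece of $W^u(P)$ near $x$, whose continuation is a graph
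$$
(\bar\xi,\zeta)=U_i(\bar\eta,t).
$$
The backward orbits of its points enter the local unstable manifold of the
point $P$ after $k_i'=k_i+O(1)$ steps. By Lemma~\ref{l.distortion}(b), for
$t=\tau_i$ this graph passes within $O(\ve_i)$ of $x_i$.

Since $k_i\to\infty$, the invariant manifold theorem with parameters shows
that $U_i$ converges, in the $C^1$ sense in $(\bar\eta,t)$, to the
continuation $U$ of the unstable leaf of $\La$ through $x$. Reversing time,
we obtain pieces of $W^s(Q)$, given by $(\zeta,\bar\eta)=S_i(\bar\xi,t)$,
which converge to the continuation $S$ of the stable leaf of $\Si$ through
$x$. The derivatives $\partial_{\bar\eta}U$ and $\partial_{\bar\xi}S$ vanish
at $(0,0)$. So, for small $t$, the system
\begin{equation}\label{e.strong}
\bar\xi=U_i^{\bar\xi}(\bar\eta,t),\qquad \bar\eta=S_i^{\bar\eta}(\bar\xi,t)
\end{equation}
has a unique small solution. Let $\De_i(t)$ be the value of
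$U_i^\zeta-S_i^\zeta$ at that solution. Then $\De_i$ converges in the $C^1$
sense to the function $\De$ defined likewise from $U$ and $S$.

Let $z(t)$ be the point of $U$ with $\bar\eta=0$, and let $\dot z_j$ be the
velocity of $f_t^j(z(t))$ at $t=0$. Differentiating the orbit equation gives
$$
\omega_j(\dot z_j)-\omega_{j-1}(\dot z_{j-1})
=\omega_j\big(\partial_tf_t|_{t=0}(f^{j-1}(x))\big).
$$
The velocities are bounded for $j\le0$. Hence $\omega(\dot z_0)$ is the sum of
the terms of (\ref{e.speed}) with $j\le0$. For the corresponding point of $S$
we get minus the sum of the terms with $j\ge1$. As $d\zeta(x)$ is a nonzero
multiple of $\omega$, the derivative $\De'(0)$ is a nonzero multiple of $v$.
Rescale $\zeta$ so that $\De'(0)=1$.

Both graphs pass within $O(\ve_i)$ of $x_i$ at $t=\tau_i$, so
$\De_i(\tau_i)=O(\ve_i)$. Therefore $\De_i$ has a zero
$t_i=\tau_i+O(\ve_i)$, and
\begin{equation}\label{e.delta}
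\De_i(t_i+\ve_i\rho_i\mu)=\ve_i\rho_i\,(\mu+o(1)).
\end{equation}
At $t=t_i$ the two graphs meet at a point $\hat x_i$, and $\hat x_i\to x$.

\subsection{The passage from the window to the connection}

Let $t=t_i+\ve_i\rho_i\mu$ and $K_i=k_i'+n_i\pi$. The hypotheses of
Proposition~\ref{p.returns} give
\begin{equation}\label{e.slow}
n_i\to\infty,\qquad n_i|t_i|\to0,\qquad K_i|t-t_i|\to0 .
\end{equation}
Write $u=(\xi,s)$ and $\bar u=(\bar\xi,\zeta)$.

\begin{lemm}\label{l.passage}
There are a subsequence and a number $a\ne0$, both independent of $(n_i)$ and
$(\rho_i)$, with the following property. For $u$ in a fixed neighborhood of
$\{0\}\times I$ and small $\bar\eta$, there are $C^1$ functions
$\eta(u,\bar\eta)$ and $\bar u(u,\bar\eta)$ such that
$f_t^{K_i}(u,\eta)=(\bar u,\bar\eta)$. As $i\to\infty$ and $\bar\eta\to0$, the
quantities $\eta$, $D\eta$ and $\partial_{\bar\eta}\bar u$ tend to zero, and
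\begin{equation}\label{e.passage}
\bar u=U_i(\bar\eta,t)+a\,\ve_i\la^{n_i}\big((0,\phi(u))+o(1)\big).
\end{equation}
The last error tends to zero together with its derivative in $u$.
\end{lemm}

\begin{demo}
Pull back the disk $\{\bar\eta=\mbox{const}\}$ along the backward orbit of
its point on $U_i$. After $k_i'$ steps we get a disk of uniform size that is
uniformly transverse to $W^u_{loc}(P)$. By the inclination lemma, after
$n_i\pi$ further steps it contains a graph $\eta=\eta(u,\bar\eta)$ near $y$,
which converges in the $C^1$ sense to $\{\eta=0\}$. This defines $\eta$ and
$\bar u$.

For fixed $u$, the graph of $\bar u(u,\cdot)$ is the image of a piece of the
disk $\{u=\mbox{const}\}$. By the inclination lemma and the graph transform,
this piece is exponentially expanded and its image is $C^1$-close to $U_i$.
This gives the statements about $\eta$, $D\eta$ and
$\partial_{\bar\eta}\bar u$.

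To prove (\ref{e.passage}), fix a large integer $L$. Consider the
$f_{t_i}$-segment of length $K_i-L\pi$ with $z_0=\hat x_i$. Write its stable
derivative as $B_i=B_i^{(1)}B_i^{(2)}$, where $B_i^{(1)}$ accounts for the
last $k_i'$ forward steps. Comparison with the segment of $x_i$, by
Lemma~\ref{l.distortion}(b), shows that $\|B_i^{(1)}\|$ is comparable to
$\ve_i$. Pass to a subsequence along which the point
$f_{t_i}^{-k_i'}(\hat x_i)$, the plane $T_{k_i'}$ and the map
$B_i^{(1)}/\ve_i$ converge.

The map $B_i^{(2)}$ is a product of $n_i-L$ factors along the local unstable
manifold of $P$. Going backward, these factors converge exponentially,
uniformly in $i$, to the restriction of $Df^\pi_{t_i}(P)$ to the stable
space. Let $\la_i=\la+O(|t_i|)$ be its leading eigenvalue. Then
$\la_i^{-(n_i-L)}B_i^{(2)}$ converges to a map of rank one, equal to $\ell_P$
times a fixed vector. By (\ref{e.slow}), $(\la_i/\la)^{n_i}\to1$. With
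Lemma~\ref{l.distortion}(a), we conclude that
\begin{equation}\label{e.limit}
\frac{B_i}{\ve_i\la^{n_i-L}}\longrightarrow a\,(0,\ell_P)
\end{equation}
for some $a\ne0$ independent of $L$ and $(n_i)$.

Now consider the pull-back of $\{\bar\eta=\mbox{const}\}$ by $K_i-L\pi$
steps. It is $C^1$-close to the local stable manifold of $P$. It contains the
point $f_t^{L\pi}(u,\eta)$, which converges to $f^{L\pi}(u,0)=O(\la^L)$. It
also contains the preimage of the point of $U_i$, which converges to $P$. We
apply Lemma~\ref{l.distortion}(b) on a ball of radius $O(\la^L)$ in this disk
containing both points. By (\ref{e.slow}), $\sigma=O(\la^L)+o(1)$. Together
with (\ref{e.limit}), this shows that on that ball the derivative of
$f_t^{K_i-L\pi}$ is
$$
a\,\ve_i\la^{n_i-L}\big((0,\ell_P)+O(\la^L)+o(1)\big).
$$
Integrate between the two points. Since $f^{L\pi}(\cdot,0)$ is $O(\la^L)$ in
the $C^1$ norm, we get
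$$
\frac{\bar u-U_i(\bar\eta,t)}{a\,\ve_i\la^{n_i}}
=\big(0,\ \la^{-L}\ell_P(f^{L\pi}(u,0))\big)+O(\la^L)+o(1).
$$
By the chain rule, the same formula holds for the derivatives in $u$. Here
$o(1)$ is taken with $L$ fixed, and the constant in $O(\la^L)$ does not depend
on $L$. Letting $L\to\infty$ and using (\ref{e.phi}) gives
(\ref{e.passage}).
\end{demo}

\subsection{End of the proof of Proposition~\ref{p.returns}}

Apply Lemma~\ref{l.passage} to the inverse family and to $\Si$. We obtain
$b\ne0$ and, for each $u'=(s',\eta')$ and small $\bar\xi$, a point
$(\xi',u')$ near $y$. This point has a backward iterate
$(\bar\xi,\zeta,\bar\eta)$ with
\begin{equation}\label{e.passage2}
(\zeta,\bar\eta)=S_i(\bar\xi,t)
+b\,\ve_i\ga^{-m_i}\big((\psi(u'),0)+o(1)\big),
\end{equation}
and the analogous estimates on derivatives hold. We get a return to the
window whenever the points in (\ref{e.passage}) and (\ref{e.passage2})
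coincide.

First equate their $\bar\xi$ and $\bar\eta$ coordinates. This is a
contracting system in $(\bar\xi,\bar\eta)$. It differs from (\ref{e.strong})
by terms that are $o(\ve_i\rho_i)$, together with their derivatives in
$(u,u')$. Its solution therefore differs from that of (\ref{e.strong}) by
$o(\ve_i\rho_i)$, in the $C^1$ norm as a function of $(u,u')$.

Now equate the $\zeta$ coordinates, divide by $\ve_i\rho_i$, and use
(\ref{e.delta}). We obtain
$$
X\,\psi(s',\eta')=\mu+Y\,\phi(\xi,s)+o(1),
$$
with an error that is small in the $C^1$ norm. Since $\psi'\ne0$, this
determines $s'$ as a function of $(\xi,s,\eta')$. The corresponding functions
$\xi'$ and $\eta$ tend to zero in the $C^1$ norm.

Pass to the $\kappa_i$-box. The dependence of $s'$ on the rescaled $\xi$ and
$\eta'$ is $O(\kappa_i)$. The rescaled $\xi'$ and $\eta$ are $o(1)/\kappa_i$
in the $C^1$ norm. So are the continuations of the pieces $\{\xi=0\}$ and
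$\{\eta=0\}$ of $W^u(Q)$ and $W^s(P)$. Hence (B1) and (i) hold if
$\kappa_i\to0$ slowly enough.

For (ii), repeat the computation with (\ref{e.passage}) replaced by
$\bar u=U_i(\bar\eta,t)$. This removes the term $Y\phi$. Statement (iii) is
symmetric. \hfill$\Box$

\section{Density points: Proof of Theorem~\ref{t.ae}}\label{s.ae}

The inverse family separates the same two leaves, so it also has nonzero
speed. It therefore suffices to prove the first half of stability: $\La$ is
homoclinically related to a blender for a saddle of $\Si$.

A basic set and its continuations are the maximal invariant sets in an
isolating neighborhood, which can be chosen from a countable collection. So
we may fix continuations $\La_t$, $\Si_t$ over an interval, and an integer
$N$. Let $E$ be the set of parameters $t$ such that
\begin{itemize}
\item $f_t$ has a partially hyperbolic cycle $(\La_t,\Si_t,x,y)$ with
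$(t,x)\in\cX_N$, and
\item $\La_t$ is not homoclinically related to any blender for a saddle of
$\Si_t$.
\end{itemize}
We must show that $E$ is null.

Otherwise, some interior parameter in $E$, say $0$, is a point of outer
density one of $E$. Then there are $r_i\to0^+$ and $\vartheta_i\to0^+$ such
that
\begin{equation}\label{e.noholes}
\mbox{every subinterval of $[-r_i,r_i]$ of length at least
$\vartheta_ir_i$ meets $E$.}
\end{equation}
Choose $\rho_i\to0^+$ so slowly that $\vartheta_i/\rho_i^4\to0$ and
$r_i\log\rho_i\to0$. Use the cycle of $f_0$ to fix $P$, $Q$, $\phi$, $\psi$
and $I$ as in Section~\ref{ss.window}. We pass to subsequences without
further notice.

\medskip
\noindent{\bf The first connection: a contraction.}
Apply Proposition~\ref{p.returns} to the constant sequence $(0,x)\in\cX_N$,
with $\ve_i=r_i\rho_i$. It gives $t_i=O(r_i\rho_i)$ and numbers $a,b$. Choose
$n_i$ and $m_i$ so that the limits $Y$ and $X$ exist and are nonzero. By
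adding a constant to $n_i$, we can make $|Y/X|$ as small as we like.

Recall that $\psi(0)=1$. Hence there is a compact interval $A_1$ around $X$
such that, for $\mu\in A_1$, the map
$$
s\mapsto\psi^{-1}\Big(\frac{\mu+Y\phi(s)}{X}\Big)
$$
is a contraction of $I$, and $\psi^{-1}(\mu/X)\in\inte I$.

For large $i$, the interval $t_i+r_i\rho_i^2A_1$ lies in $[-r_i,r_i]$. By
(\ref{e.noholes}) it contains a parameter
$$
\tau_i=t_i+r_i\rho_i^2\mu_i\in E .
$$
We may assume that $\mu_i\to\mu_\infty\in A_1$. Let $g$ be the contraction
corresponding to $\mu_\infty$, and let $p\in\inte I$ be its fixed point.

\medskip
\noindent{\bf The second connection: an expansion.}
Since $\tau_i\in E$, there are points $x_i$ with $(\tau_i,x_i)\in\cX_N$. Apply
Proposition~\ref{p.returns} to this sequence, with $r_i\rho_i^3$ in place of
$\ve_i$, and with the same $\rho_i$ and the same window. We get
$t_i'=\tau_i+O(r_i\rho_i^3)$. As before, we obtain nonzero limits $Y'$ and
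$X'$, and we can make $|X'|$ as small as we like with $Y'$ fixed.

Consider the parameters
\begin{equation}\label{e.param}
t=t_i'+r_i\rho_i^4\,\nu,
\end{equation}
and define
$$
z_\nu=\phi^{-1}\Big(-\frac{\nu}{Y'}\Big),\qquad
c_\nu(s)=\phi^{-1}\Big(\frac{X'\psi(s)-\nu}{Y'}\Big).
$$
Choose the interval $A$ of values of $\nu$ so that $z_\nu$ runs over a compact
neighborhood of $p$ in $\inte I$. For small $|X'|$, each $c_\nu$ is a
contraction of $I$ whose fixed point $q_\nu$ is close to $z_\nu$. Thus
$p-q_\nu$ takes both signs. Also $q_\nu\ne z_\nu$, because $X'\psi\ne0$. So
$(g,c_\nu,z_\nu)$ is a crossing system.

\medskip
\noindent{\bf Conclusion.}
Take $\kappa_i\to0$ slowly enough for both applications of
Proposition~\ref{p.returns}. For the parameters (\ref{e.param}), the second
application gives (B1), (B3) and the branch over $c_\nu^{-1}$. These
parameters also satisfy
$$
\frac{t-t_i}{r_i\rho_i^2}=\mu_i+O(\rho_i)\longrightarrow\mu_\infty,
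$$
uniformly for $\nu\in A$. So the first application gives the branch over $g$
and (B4).

By Proposition~\ref{p.blender}, for large $i$ and every
$t\in t_i'+r_i\rho_i^4A'$ there is a blender for $Q$ homoclinically related
to $P$, and hence to $\La_t$. This interval is therefore disjoint from $E$.
But it lies in $[-r_i,r_i]$, and its length exceeds $\vartheta_ir_i$ for
large $i$. This contradicts (\ref{e.noholes}) and proves
Theorem~\ref{t.ae}. \hfill$\Box$

\section{Typical perturbations and homoclinic classes: Proof of
Theorem~\ref{t.prev}}\label{s.prev}

\noindent{\bf Proof of (a).}
For small $t$, the map $f_t=V^t\circ f$ is partially hyperbolic and preserves
the central orientation, and $V$ is still positively transverse to its bundle
$E^{ss}\oplus E^{uu}$. Its basic sets have index $\dim E^{uu}$ or
$\dim E^{uu}+1$, so all its cycles are partially hyperbolic. Since
$\partial_tf_t=V\circ f_t$, all the terms of (\ref{e.speed}) are nonzero and
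have the same sign. Theorem~\ref{t.ae} applies.

\medskip
\noindent{\bf Proof of (b).}
Fix $a$ and a partially hyperbolic cycle of $f_a$. Its speed in the family
$\exp(\sum a_jV_j+tV)\circ f$ is a $C^0$-continuous linear functional of $V$.
By (\ref{e.speed}), this functional is an absolutely convergent sum of nonzero
covectors at distinct points, so it is not zero. As the span of the $V_j$ is
dense, the cycle has nonzero speed with respect to some coordinate $a_j$.

Let $Z_j$ be the set of $a\in[-1,1]^\NN$ for which $f_a$ has a partially
hyperbolic cycle that is not stable and has nonzero speed with respect to
$a_j$. This set is a countable union of compact sets. Indeed, fix the
continuations of $\La$ and $\Si$ over a compact set of parameters, and impose
the bounds defining $\cX_N$ on $x$ and the analogous transit and domination
bounds on $y$. These conditions are closed, and so is the failure of
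stability.

By Theorem~\ref{t.ae}, $Z_j$ meets each line in the $j$-th direction in a
null set. By Fubini's theorem $Z_j$ is null, and so is $\bigcup_jZ_j$.

\medskip

Since the conditions defining stability and partial hyperbolicity are
$C^1$-open, the last assertion of Theorem~\ref{t.prev} follows by applying the
next lemma to $f$ and to $f^{-1}$.

\begin{lemm}
Let $f$ be partially hyperbolic, and let the saddle $P$ be homoclinically
related to a blender $\Ga$ for the saddle $Q$. Then $H(Q)\subset H(P)$.
\end{lemm}

\begin{demo}
Let $D\subset W^s(Q)$ be the disk in the definition of the blender. The
manifold $W^u(Q)$ meets $W^s(\Ga)$ transversely, and hence also $W^s(P)$. So
$W^s(P)$ contains a disk $D_0$, of the same dimension as $D$, that crosses
$W^u(Q)$ transversely.

Let $O$ be a neighborhood of a point of transverse intersection of $W^s(Q)$
and $W^u(Q)$. By the inclination lemma, some backward iterate of $D_0$
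contains a disk $D_1\subset O$ that crosses $W^u(Q)$ transversely. By the
same lemma, some backward iterate of $D_1$ contains a disk $C^1$-close to
$D$. Therefore $D_1\subset W^s(P)$ meets an unstable leaf of $\Ga$.

That leaf is tangent to $E^{uu}$ and $W^s(P)$ is tangent to
$E^{ss}\oplus E^c$, so they meet transversely. Since $\Ga$ is transitive and
related to $P$, the manifold $W^u(P)$ accumulates on this leaf in the $C^1$
sense. Hence $O$ contains a transverse homoclinic point of $P$.
\end{demo}

\section{Positive density: Proof of Theorem~\ref{t.density}}\label{s.density}

We use the window at the given point $y$, where $\phi(0)=\psi(0)=1$. By
nondegeneracy $|\phi'(0)|\ne|\psi'(0)|$. Passing to the inverse family if
necessary, we assume that $|\phi'(0)|<|\psi'(0)|$. Take $I$ so small that
$\psi^{-1}\circ\phi$ is a contraction of $I$. Its fixed point is $0$.

Suppose that there are $r_i\to0^+$ with
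$\vartheta_i=\Leb(R\cap[-r_i,r_i])/r_i\to0$. Choose $\ve_i$ with
$\ve_i/r_i\to0$ and $\vartheta_ir_i/\ve_i\to0$. Apply
Proposition~\ref{p.returns} to the constant sequence $(0,x)$. It gives
$t_i=O(\ve_i)$ and numbers $a,b$.

Since $\log\la/\log\ga$ is irrational, there are $n_i,m_i\to\infty$ with
$|b|\ga^{-m_i}/(|a|\la^{n_i})\to1$. By repeating terms, we can make these
sequences grow so slowly that $\rho_i=|a|\la^{n_i}$ satisfies
$$
\ve_i\log\rho_i\to0,\qquad \frac{\vartheta_ir_i}{\ve_i\rho_i}\to0 .
$$
We may add any fixed integers $j$ to $m_i$ and $l$ to $n_i$, without changing
$\rho_i$. After changing the sign of $\mu$ if $a<0$, the relation
(\ref{e.model}) becomes
\begin{equation}\label{e.lattice}
\pm\,\ga^{-j}\,\psi(s')=\mu+\la^l\,\phi(s),\qquad j,l\in\ZZ,
\end{equation}
where the sign is that of $ab$.

Let $A$ be a small interval centered at $-1$, and put
$z_\mu=\phi^{-1}(-\mu)$. For $l=0$ and large $j$, the relation
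(\ref{e.lattice}) defines a contraction $c_\mu\colon s'\mapsto s$. Its fixed
point $q_\mu$ differs from $z_\mu$, and is as close to $z_\mu$ as we like. It
remains to choose $g_\mu$.

\medskip
\noindent{\bf Case $ab>0$.}
By irrationality, we can let $j,l\to-\infty$ with $\ga^j\la^l\to1$. Then
$$
g_\mu(s)=\psi^{-1}\big(\ga^j\mu+\ga^j\la^l\phi(s)\big)
$$
converges to $\psi^{-1}\circ\phi$, uniformly for $\mu\in A$. For a suitable
pair $(j,l)$, it is a contraction whose fixed point $p_\mu$ is as close to
$0$ as we like. Since $z_\mu$ changes sign at $\mu=-1$, condition (C2) holds.

\medskip
\noindent{\bf Case $ab<0$.}
Take $j=0$ and $l$ large. Then
$$
g_\mu(s)=\psi^{-1}\big(-\mu-\la^l\phi(s)\big)
$$
is a contraction whose fixed point is as close to $\psi^{-1}(-\mu)$ as we
like. The difference $\psi^{-1}(-\mu)-\phi^{-1}(-\mu)$ changes sign at
$\mu=-1$, because $\psi'(0)\ne\phi'(0)$. Again (C2) holds.

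\medskip

In both cases $(g_\mu,c_\mu,z_\mu)$ is a crossing system, and
Proposition~\ref{p.returns} gives (B1)--(B3). By
Proposition~\ref{p.blender}, for large $i$ the set $R\cap[-r_i,r_i]$ contains
an interval of length $\ve_i\rho_i|A'|$. This exceeds $\vartheta_ir_i$ for
large $i$, a contradiction. Finally, a diffeomorphism with a robust cycle has
saddles of different indices in one chain recurrence class, so its chain
recurrent set is not hyperbolic. \hfill$\Box$

\end{document}
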